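\documentclass[twocolumn,preprintnumbers,amsmath,amssymb]{revtex4}

\begin{document}

\title{Chance from certainty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}

According to the \emph{non-deterministic choice theorem}, physical systems can behave unpredictably if their meet properties are testable. We show that a single actual meet property of two entities can force an outcome to be as unpredictable as a fair coin, to any desired accuracy. For every $\epsilon>0$ we construct a \emph{product observation} made of $O(\epsilon^{-3})$ tests, which a pair of four-level quantum entities passes with certainty. In every non-signalling theory that reproduces this certainty, one of the tests gives the two observers a common fair bit, up to an error $\epsilon$. This holds however biased the choice of the test may be, provided no test is excluded. Earlier results of this strength, based on certainties alone, required a number of observers growing with the accuracy. We also show that neither the number of observers nor the dimension four can be lowered, that $\epsilon=0$ is impossible in any finite experiment, and that larger entities yield any number of bits in one observation. As an application, two apparatuses suffice to turn an arbitrarily weak public Santha-Vazirani source into shared secret bits, against a non-signalling adversary.

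\end{abstract}

\maketitle

\section{Premise}
\label{premise}

This article strengthens the \emph{non-deterministic choice theorem}, which Sassoli de Bianchi~\cite{Observer} formulated on the basis of ideas of Piron~\cite{Piron}. We keep the language of the Geneva-Brussels school. A property is \emph{actual} when its test is certain to succeed. A \emph{meet property} is a conjunction of properties. It is tested by a \emph{product observation}, in which one of the component tests is chosen unpredictably and then performed.

Readers trained in quantum information will recognize a product observation on two separated entities as a nonlocal game, and the actuality of the meet property as perfect play. In their terms, our main result is a family of two-player pseudo-telepathy games in which \emph{every} perfect non-signalling strategy has an almost unbiased output bit. Its proof needs only elementary geometry and is given in full.

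\section{Introduction}
\label{introduction}

The theorem of Ref.~\cite{Observer} is established with a piece of wood. An observer decides unpredictably whether to test it for floatability or for non-burnability. The first test would succeed and the second would fail, so the answer cannot be foretold. But all this unpredictability is borrowed from the observer. If the choice is almost predictable, so is the answer, and once the choice is known nothing remains uncertain.

Conway and Kochen~\cite{CK} obtain more. From some certainties about two spin-$1$ entities, and from the requirement that neither responds to the choice made on the other, they deduce that the outcomes cannot all be determined, even when the choices are given. Their conclusion, however, is only the failure of determinism. It leaves room for a hidden description which predicts any one selected outcome very well.

How much chance, then, can certainties impose? With five observers they can confine the probability of a bit to the interval $[1/4,3/4]$, and the bit can be made almost fair by letting the number of observers grow~\cite{Gallego,Dhara}. For two observers the evidence has been discouraging. Ramanathan, Liu and Wu~\cite{RLW} considered games won with certainty using a maximally entangled state. Under a graph-theoretic condition met by the standard examples, they proved that a non-signalling adversary can know in advance the outcome of any one observation.

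We shall see that a slight departure from maximal entanglement reverses this situation.

\section{Questions with certain answers}
\label{questions}

Two observers, Alice and Bob, each hold an entity. A \emph{test} consists of an observation for Alice, an observation for Bob, and a rule saying which pairs of outcomes count as a success. Each observation has finitely many outcomes, and may occur in several tests. A finite list of tests defines a meet property, together with its product observation.

A \emph{behavior} assigns to each test a probability distribution on the pairs of outcomes. It is \emph{non-signalling} if the distribution of Alice's outcome depends only on her observation, and likewise for Bob. A behavior need not come from quantum mechanics. In particular, an outcome that quantum mechanics represents by a given projection may have different probabilities in different observations.

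We write $\delta$ for the largest probability of failure among the tests of the list. The meet property is actual precisely when $\delta=0$.

One test, the \emph{target}, will be singled out. From their respective outcomes in it, Alice and Bob compute strings $a$ and $b$ of $k$ bits. The \emph{unfairness} of a behavior is the total variation distance between the distribution of $(a,b)$ and that of two equal, uniformly distributed strings. Until Section~\ref{many} we take $k=1$, in which case the unfairness is at most
\begin{equation}
\label{unfair}
P(a\neq b)+\left|P(a=0)-\tfrac12\right|.
\end{equation}

\section{The fair outcome theorem}
\label{theorem}

We can now state the main result.\\

\noindent\textbf{Theorem 1}: \emph{There is a constant $C$ such that, for every $0<\epsilon<1$, there is a list of at most $C\epsilon^{-3}$ tests, with four outcomes for Alice and two for Bob, having the following properties.}

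\emph{(i) A pair of four-level quantum entities passes every test with certainty.}

\emph{(ii) In every non-signalling behavior, the bits produced by the target have unfairness at most}
\begin{equation}
\label{main}
\epsilon+C\epsilon^{-3}\delta .
\end{equation}

To see what this says about prediction, let $h$ denote any information that is settled before the test is chosen. It may describe the entities, the apparatuses, or both. Suppose that, given $h$, the behavior is non-signalling and each test has a nonzero chance of being chosen. These chances may be as small as we like and may depend on $h$ in any way.

If the product observation succeeds with probability one, then $\delta=0$ for almost every $h$. Hence, for almost every $h$,
\begin{equation}
\label{hidden}
\left|P(a=0\,|\,h,\text{target})-\tfrac12\right|\leq\epsilon .
\end{equation}
Someone who knows both $h$ and the observers' choice thus guesses Alice's bit with probability at most $\frac12+\epsilon$. The only empirical input is that a certain observation never fails.

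The proof occupies the next three sections. We first describe the tests and the inequalities they impose. We then show that these make the probability of an outcome almost independent of the observation in which it occurs. Finally, we show that two outcomes which are mirror images of each other have almost the same probability.

\section{A slightly unbalanced pair}
\label{pair}

Fix an even integer $n\geq4$ and put $\tau=n^{-2}$. Throughout the proof, $O(\cdot)$ denotes a quantity whose absolute value is at most a universal constant times the argument.

All our observations are described by real subspaces of $\mathbb{R}^4$. We write a vector of $\mathbb{R}^4$ as a pair $(z,w)$ of complex numbers. These are only convenient plane coordinates: spans are real, and the scalar product is $z\cdot z'+w\cdot w'$, with $z\cdot z'=\mathrm{Re}(\bar z z')$. A nonzero vector also stands for the line it spans. A \emph{frame} is a set of four mutually orthogonal lines.

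Define
\begin{equation}
K(z,w)=(z,e^{\tau}w),
\end{equation}
and prepare the two entities in the state
\begin{equation}
\label{state}
|\psi\rangle\propto|11\rangle+|22\rangle+e^{\tau}\left(|33\rangle+|44\rangle\right),
\end{equation}
where the first two basis vectors span the $z$-plane and the last two the $w$-plane.

In the test $(B,W)$, Alice measures in the frame $B$ and obtains a line $v$. Bob measures the projection on the subspace $W$ and obtains ``yes'' or ``no.'' The test fails in two cases only: if $Kv\subset W$ and Bob obtains ``no,'' or if $Kv\perp W$ and he obtains ``yes.'' In the state~(\ref{state}), Alice's outcome $v$ leaves Bob's entity in the state $Kv$. No such test ever fails, and this proves (i), whichever tests we retain.

Consider now any non-signalling behavior. Let $q(W)$ be the probability of Bob's ``yes.'' If a subspace $V$ is spanned by lines of $B$, let $p(V|B)$ be the probability that Alice's outcome lies in $V$. In the test $(B,KV)$, an outcome in $V$ requires ``yes.'' In the test $(B,K^{-1}V)$, an outcome $v$ outside $V$ requires ``no,'' because $v\perp V$ gives $Kv\perp K^{-1}V$. Therefore
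\begin{equation}
\label{link}
q(K^{-1}V)-\delta\leq p(V|B)\leq q(KV)+\delta .
\end{equation}
We call each of these two inequalities a \emph{link}. Each link comes from one test.

We shall use links freely and count them as we go. Which links are used depends on $n$ alone, never on the behavior.\footnote{Whenever we need a frame containing some given orthogonal lines, we fix one such frame once and for all. For observations that do not end up on the list, $p$ and $q$ can be given arbitrary admissible values.} The list of Theorem~1 consists of the tests behind these links, together with the target.

Two consequences of~(\ref{link}) are immediate. Using a frame that contains $Kv$, we find
\begin{equation}
\label{ladder}
q(v)\leq q(K^2v)+2\delta .
\end{equation}
For $\delta=0$, this is the step of Hardy's ladder argument~\cite{Ladder}. Summing instead over the lines of a frame $B$, we find
\begin{equation}
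\label{shifted}
\sum_{v\in B}q(K^{-1}v)-4\delta\leq1\leq\sum_{v\in B}q(Kv)+4\delta .
\end{equation}

The \emph{weight} of the line $v=(z,w)$ is the number $x(v)=|w|^2/(|z|^2+|w|^2)$. The map $K$ changes a weight $x$ into
\begin{equation}
\sigma x=\frac{e^{2\tau}x}{1-x+e^{2\tau}x}.
\end{equation}
The map $\sigma$ is an increasing bijection of $(0,1)$, and for every integer $j$,
\begin{equation}
\label{sigma}
|\sigma^jx-x|\leq\tfrac12|j|\tau,\qquad \sigma^j(1-x)=1-\sigma^{-j}x .
\end{equation}
The bound holds because, along the curve $(z,e^sw)$, the weight has derivative $2x(1-x)\leq\frac12$.

\section{How the context fades}
\label{context}

If $K$ were the identity and $\delta$ were zero, (\ref{link}) would say that $p(v|B)$ does not depend on $B$. In our case it only places $p(v|B)$ between two values of $q$. These belong to nearby lines, but we have no reason yet to think that $q$ is continuous. Our first task is to exclude jumps.

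Let $Z(z,w)=(z,-w)$ and $J(z,w)=(iz,iw)$. These orthogonal maps commute with each other and with $K$. Put
\begin{align}
S(v)&=q(v)+q(Zv)+q(Jv)+q(ZJv),\\
H(x)&=S\big((\sqrt{1-x},\sqrt{x})\big),
\end{align}
so that $0\leq H\leq4$. Symmetrizing over quarter-turns is a device from Gleason's proof~\cite{Gleason}. Here it produces a quantity that essentially depends only on the weight.\\

\noindent\textbf{Lemma 1}: \emph{If $v$ has weight $x\in(0,1)$, then $O(1)$ links imply}
\begin{equation}
\label{SH}
H(\sigma^{-8}x)-24\delta\leq S(v)\leq H(\sigma^8x)+24\delta .
\end{equation}

To prove this, call two vectors \emph{doubly orthogonal} if their $z$-parts are orthogonal and their $w$-parts are orthogonal. Such vectors remain orthogonal under all powers of $K$. Suppose that two doubly orthogonal pairs $v_1,v_2$ and $v_1',v_2'$ span the same plane $V$. Take a frame $B$ containing $Kv_1,Kv_2$ and a frame $B'$ containing $K^3v_1',K^3v_2'$. Then
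\begin{align}
q(v_1)+q(v_2)&\leq p(KV|B)+2\delta\nonumber\\
&\leq q(K^2V)+3\delta\nonumber\\
&\leq p(K^3V|B')+4\delta\nonumber\\
&\leq q(K^4v_1')+q(K^4v_2')+6\delta .
\label{plane}
\end{align}

For $v=(z,w)$, the four lines in $S(v)$ can be grouped into doubly orthogonal pairs in two ways. The pairs $\{v,Jv\}$ and $\{Zv,ZJv\}$ span the planes $\{(cz,\pm cw):c\in\mathbb{C}\}$. These planes do not change when $v$ is replaced by $(e^{i\theta}z,e^{i\theta}w)$. The pairs $\{v,ZJv\}$ and $\{Zv,Jv\}$ span the planes $\{(cz,\pm\bar cw):c\in\mathbb{C}\}$, which do not change when $v$ is replaced by $(e^{i\theta}z,e^{-i\theta}w)$.

For either replacement $v\to v'$, two uses of~(\ref{plane}) give $S(v)\leq S(K^4v')+12\delta$. One replacement of each kind takes $v$ to any line $v''$ of the same weight, so $S(v)\leq S(K^8v'')+24\delta$. Both halves of~(\ref{SH}) are instances of this inequality.\hfill$\square$\\

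\noindent\textbf{Lemma 2}: \emph{For $\alpha,\beta\in(0,1)$, $O(1/\tau)$ links imply}
\begin{equation}
\label{lip}
H(\beta)-H(\alpha)\leq96\left(|\beta-\alpha|+29\tau\right)+192\delta .
\end{equation}

The idea is to copy the difference $H(\beta)-H(\alpha)$ many times along a sequence of auxiliary weights. Since $H$ is bounded, the difference must be small.

Let $x_1,x_2,x_3$ be positive with sum $1$. Take an orthogonal $3\times3$ matrix whose last column is $(\sqrt{x_1},\sqrt{x_2},\sqrt{x_3})$. Its rows give three orthogonal lines in $\mathbb{C}\times\mathbb{R}$ with these weights, and $v_4=(0,i)$ completes them to a frame. We add~(\ref{shifted}) over this frame and its images under $Z$, $J$ and $ZJ$, and apply Lemma~1. Since $K$ fixes the line $v_4$, we obtain, with $c_0=4-S(v_4)$,
\begin{align}
\sum_{l=1}^3H(\sigma^{-9}x_l)&\leq c_0+88\delta,\label{upper}\\
\sum_{l=1}^3H(\sigma^{9}x_l)&\geq c_0-88\delta.\label{lower}
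\end{align}

Put $D=|\beta-\alpha|+27\tau$. If $D>1/24$, then $H(\beta)-H(\alpha)\leq4<96D$ and there is nothing to prove. Suppose then that $D\leq1/24$, and consider first the case $\alpha,\beta\leq2/3$. Starting from $u_0=1/6$, define
\begin{align}
y_j&=1-\sigma^9\beta-\sigma^9u_j,\nonumber\\
y_j'&=1-\sigma^{-9}\alpha-\sigma^{-18}y_j,\\
u_{j+1}&=\sigma^9y_j'.\nonumber
\end{align}
As long as $|u_j-\frac16|\leq\frac1{12}$, we have $y_j\geq\frac1{12}-9\tau>0$. Moreover,
\begin{align}
y_j'-u_j={}&(\sigma^9\beta-\sigma^{-9}\alpha)+(\sigma^9u_j-u_j)\nonumber\\
&+(y_j-\sigma^{-18}y_j),
\end{align}
which by~(\ref{sigma}) has absolute value at most $D-\frac92\tau$. Hence $y_j'>0$ and $|u_{j+1}-u_j|\leq D$. We can therefore take $L=\lfloor1/(12D)\rfloor\geq1/(24D)$ steps.

Apply~(\ref{upper}) to the weights $(\sigma^9\beta,\sigma^9u_j,y_j)$ and~(\ref{lower}) to the weights $(\sigma^{-9}\alpha,\sigma^{-18}y_j,y_j')$. On subtracting, the term $H(\sigma^{-9}y_j)$ cancels, and we are left with
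\begin{equation}
H(\beta)-H(\alpha)\leq H(u_{j+1})-H(u_j)+176\delta .
\end{equation}
Averaging over $j=0,\dots,L-1$ gives
\begin{equation}
\label{firstcase}
H(\beta)-H(\alpha)\leq96D+176\delta .
\end{equation}
Each step used $O(1)$ links, and $L=O(1/\tau)$. We note that~(\ref{firstcase}) now holds for all $\alpha,\beta\leq2/3$, whatever the value of $D$.

In the remaining case, $D\leq1/24$ and both $\alpha$ and $\beta$ exceed $5/8$. Let $v=(\sqrt{1-x},\sqrt x)$ and $v'=(\sqrt x,\sqrt{1-x})$. Adding~(\ref{shifted}) over the frame $\{v,Jv,Zv',ZJv'\}$ and its image under $Z$, we get
\begin{align}
H(\sigma^{-1}x)+H(1-\sigma x)&\leq2+8\delta,\\
H(\sigma x)+H(1-\sigma^{-1}x)&\geq2-8\delta .
\end{align}
Taking $x=\sigma\beta$ in the first inequality and $x=\sigma^{-1}\alpha$ in the second shows that $H(\beta)-H(\alpha)$ is at most
\begin{equation}
H(1-\sigma^{-2}\alpha)-H(1-\sigma^2\beta)+16\delta .
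\end{equation}
The two new weights are below $2/3$ and differ by at most $|\beta-\alpha|+2\tau$. So~(\ref{firstcase}) applies to them and yields~(\ref{lip}).\hfill$\square$\\

We now pass from the sum $S$ back to a single line.\\

\noindent\textbf{Lemma 3}: \emph{For every line $v$ and integer $m\geq1$, $O(m+1/\tau)$ links imply}
\begin{equation}
q(K^{2m}v)-q(v)=O(x'-x+\tau+m\delta),
\end{equation}
\emph{where $x$ and $x'$ are the weights of $v$ and $K^{2m}v$.}\\

If $x$ is $0$ or $1$, the two lines coincide. Otherwise, consider the four differences $q(K^{2m}gv)-q(gv)$, for $g=1,Z,J,ZJ$. By~(\ref{ladder}), each is at least $-2m\delta$. By Lemma~1, their sum is at most $H(\sigma^8x')-H(\sigma^{-8}x)+48\delta$. By Lemma~2, this is at most $96(x'-x+37\tau)+240\delta$. Each single difference is then at most the same quantity plus $6m\delta$.\hfill$\square$\\

From now on we write
\begin{equation}
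f(v)=q(Kv),\qquad\eta=\tau+\delta/\tau .
\end{equation}
Lemma~3, applied to $K^{-1}v$ with $m=1$, closes the gap in~(\ref{link}). For every frame $B$ and every $v\in B$, we get $p(v|B)=f(v)+O(\eta)$. Consequently,
\begin{equation}
\label{frame}
\sum_{v\in B}f(v)=1+O(\eta).
\end{equation}
The map $T=K^{2n^2}$ multiplies $w$ by the fixed factor $\Lambda=e^2$. Lemma~3, applied to $Kv$ with $m=n^2$, gives
\begin{equation}
\label{stretch}
f(Tv)-f(v)=O\big(x(Tv)+\eta\big).
\end{equation}
Each use of~(\ref{frame}) or~(\ref{stretch}) costs $O(n^2)$ links.

Relation~(\ref{frame}) is, approximately, what a maximally entangled state would have given us. Relation~(\ref{stretch}) is what we gain from the imbalance. Although $K$ tends to the identity as $n$ grows, $T$ does not.

\section{Piron's descent}
\label{descent}

Fix $\omega\in\{1,i\}$, and write $[z]$ for the line through $(z,\omega)$. Its weight is $1/(1+|z|^2)$, and $T[z]=[z/\Lambda]$. The lines $[z]$ and $[z']$ are orthogonal exactly when $z\cdot z'=-1$. Three points whose pairwise scalar products equal $-1$ will be called a \emph{triad}. Their lines form a frame together with $(0,i\omega)$. Our aim is to bound
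\begin{equation}
G(z)=f([z])-f([-z]).
\end{equation}
We begin near the origin, where we need a bound of second order.\\

\noindent\textbf{Lemma 4}: \emph{For $0<|r|\leq1$, $O(n^2)$ links imply $G(r)=O(|r|^2+\eta)$.}\\

Put $\rho=|r|$, and choose $\gamma\in(0,1)$ such that
\begin{equation}
\label{gamma}
(\Lambda+\Lambda^{-1})\frac{\gamma}{\sqrt2}=1+\gamma^2+\frac{\gamma^2\rho^2}{2}.
\end{equation}
This is possible because the left side is the smaller at $\gamma=0$ and the larger at $\gamma=1$. For $j=0,\dots,4$, let $r_j=e^{ij\pi/4}r$ if $j$ is even, and $r_j=\gamma e^{ij\pi/4}r$ if $j$ is odd. Thus $r_0=r$ and $r_4=-r$.

Let $r',r''$ be two consecutive points of this sequence. Their scalar product is $\gamma\rho^2/\sqrt2$ and their Gram determinant is $\Delta=\gamma^2\rho^4/2$. Define $s,s'\in\mathbb{C}$ by
\begin{align}
s\cdot r'&=-1,& s\cdot r''&=-\Lambda,\nonumber\\
s'\cdot r'&=-1,& s'\cdot r''&=-\Lambda^{-1}.
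\end{align}
Inverting the Gram matrix and using~(\ref{gamma}), we find
\begin{equation}
s\cdot s'=\frac{|r'|^2+|r''|^2-(\Lambda+\Lambda^{-1})\,r'\cdot r''}{\Delta}=-1 .
\end{equation}
Hence both $(r',s,s')$ and $(r'',s/\Lambda,\Lambda s')$ are triads.

Each of the points $s$, $s'$, $s/\Lambda$, $\Lambda s'$ has scalar product $-1$ with a point of modulus at most $\rho$. So its modulus is at least $1/\rho$, and its line has weight at most $\rho^2$. Since $[s/\Lambda]=T[s]$ and $[s']=T[\Lambda s']$, relation~(\ref{stretch}) shows that $f([s/\Lambda])-f([s])$ and $f([\Lambda s'])-f([s'])$ are $O(\rho^2+\eta)$. Comparing~(\ref{frame}) for the two triads gives
\begin{equation}
f([r'])-f([r''])=O(\rho^2+\eta).
\end{equation}
It remains to add this over the four consecutive pairs.\hfill$\square$\\

To carry this bound away from the origin, we use the polygonal descent that Piron introduced in his treatment of Gleason's theorem~\cite{Piron} (see also Ref.~\cite{CKM}).\\

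\noindent\textbf{Lemma 5}: \emph{For every $z\neq0$, $O(n^3)$ links imply $G(z)=O(n^{-1}+n\eta)$.}\\

The negative of a triad is a triad. By~(\ref{frame}), the sum of $G$ over any triad is therefore $O(\eta)$. Next, for $z\neq0$ let $\hat z=-z/|z|^2$. The two lines $(iz,0)$ and $(0,i\omega)$ complete both $\{[z],[\hat z]\}$ and $\{[-z],[-\hat z]\}$ to frames. Hence
\begin{equation}
\label{invert}
G(z)+G(\hat z)=O(\eta).
\end{equation}

Let $t$ be real, with $0<|t|\leq1$, and put
\begin{equation}
s=z\left(1-i\,\frac{1+|z|^{-2}}{t}\right).
\end{equation}
Both $s$ and $z(1+it)$ have scalar product $-1$ with $\hat z$, and their own scalar product is $|z|^2-(|z|^2+1)=-1$. So $(\hat z,z(1+it),s)$ is a triad. Applying~(\ref{invert}) to $z$ and to $s$, we obtain
\begin{equation}
G\big(z(1+it)\big)-G(z)=G(\hat s)+O(\eta).
\end{equation}
Now $|s|\geq(|z|+|z|^{-1})/|t|\geq2/|t|$, so that $|\hat s|\leq|t|/2$. Lemma~4 then gives, uniformly in $z$,
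\begin{equation}
\label{step}
G\big(z(1+it)\big)-G(z)=O(t^2+\eta).
\end{equation}

Take $t=\tan(\pi/n)$, and follow two paths of $n$ steps from $z$. On the first, multiply alternately by $1+it$ and $1-it$. Since $n$ is even, this path ends at $z'=(1+t^2)^{n/2}z$. On the second, multiply always by $1+it$. This path makes half a turn and ends at $-z'$. By~(\ref{step}), $G(z)$ is within $O(n^{-1}+n\eta)$ of both $G(z')$ and $G(-z')=-G(z')$, and hence of their average, which is zero. Each of the $2n$ steps used $O(n^2)$ links.\hfill$\square$\\

We can now complete the proof of Theorem~1. Let
\begin{equation}
B_*=\{(1,1),\,(i,i),\,(-1,1),\,(-i,i)\},
\end{equation}
and let $V_*$ be the span of its first two lines, which we call $v_1$ and $v_2$. The target is the test $(B_*,KV_*)$. Alice sets $a=0$ if her outcome lies in $V_*$, and Bob sets $b=0$ if he obtains ``yes.''

Up to $O(\eta)$, the difference $P(a=0)-P(a=1)$ is the sum of $G(1)$, taken with $\omega=1$, and $G(i)$, taken with $\omega=i$. Lemma~5 therefore gives
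\begin{equation}
\label{bias}
p(V_*|B_*)=\tfrac12+O(n^{-1}+n^3\delta).
\end{equation}

Since $v_1$ and $v_2$ are doubly orthogonal, some frame $B'$ contains $K^2v_1$ and $K^2v_2$. By~(\ref{link}), and by Lemma~3 with $m=1$,
\begin{align}
q(KV_*)&\leq p(K^2V_*|B')+\delta\nonumber\\
&\leq f(K^2v_1)+f(K^2v_2)+3\delta\nonumber\\
&=p(V_*|B_*)+O(\eta).
\end{align}
The event $a=0$, $b=1$ is a failure of the target, so it has probability at most $\delta$. It follows that
\begin{align}
P(a\neq b)={}&2P(a=0,b=1)\nonumber\\
&+q(KV_*)-p(V_*|B_*)=O(\eta).
\end{align}
By~(\ref{unfair}), the unfairness is at most $C_0(n^{-1}+n^3\delta)$ for a universal $C_0$, and we have used $O(n^3)$ links in all. Taking for $n$ the least even integer not below $\max(4,C_0/\epsilon)$ proves the theorem.\hfill$\square$\\

It is useful to compare this with the other two-observer arguments. Colbeck and Renner~\cite{CR} obtain an almost fair bit from chained Bell inequalities. Their tests are not passed with certainty, and the choices must be sufficiently free. Arguments of Hardy's type~\cite{Ladder,Two,HardyRA} tolerate arbitrarily biased choices. There, the certainties bound the probability of one event from above, and a bound from below has to be supplied by observed frequencies, which constrain only an average over $h$. In~(\ref{hidden}), both bounds come from the certainties and hold for almost every $h$ separately.

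Perfect play with non-maximally entangled states has been studied recently by Renner \emph{et al.}~\cite{Renner} and by Lalonde~\cite{Lalonde}. Our tests are a coarse-grained form of Lalonde's \emph{inner product games}. Chen~\cite{Chen} and Man\v{c}inska~\cite{Mancinska} have shown that perfect play can even identify such a state, assuming that the behavior is quantum. Theorem~1 assumes only that it is non-signalling. To our knowledge, under this assumption, certainties were not known to force an arbitrarily fair bit for any fixed number of observers.

\section{Many bits in one observation}
\label{many}

A single bit can always be guessed half of the time. With larger entities, the chance of guessing the outcome can be made as small as we wish.\\

\noindent\textbf{Theorem 2}: \emph{For every $k\geq1$ and $\epsilon>0$, there are a constant $C'$ and a finite list of tests, passed with certainty by two quantum entities of dimension $4^k$, whose target produces $k$-bit strings of unfairness at most $\epsilon+C'\delta$ in every non-signalling behavior.}\\

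It is enough to treat $\delta=0$. Indeed, suppose that the unfairness is at most $\epsilon/2$ whenever $\delta=0$. The non-signalling behaviors form a compact set, on which $\delta$ and the unfairness are continuous. So there is a $\delta_0>0$ such that the unfairness is at most $\epsilon$ whenever $\delta\leq\delta_0$, and we may take $C'=1/\delta_0$.

We proceed by induction on $k$, starting from Theorem~1. Take a first list giving $k$ bits $(a_1,b_1)$ with accuracy $\epsilon_1\leq2^{-k-1}$. Take as a second list that of Theorem~1, giving one bit $(a_2,b_2)$ with accuracy $\epsilon_2$. A new test consists of one test from each list, and succeeds if both do. The new target is the pair of targets. The tensor product of the two quantum realizations passes all these tests.

Consider a non-signalling behavior that never fails. If we fix one of the two component tests and ignore its outcomes, we obtain a non-signalling behavior for the other list, which never fails either. In the new target, then, $P(a_2\neq b_2)\leq\epsilon_2$. Also, when the first test is its target, $(a_1,b_1)$ has unfairness at most $\epsilon_1$, \emph{whatever the second test is}.

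Keep the first test at its target, and fix a string $s$. Define $p$ by conditioning Alice's second outcome on $a_1=s$, and $q$ by conditioning Bob's second outcome on $b_1=s$. Each involves the data of one observer only, and so does not depend on the other's observation. The two conditioning events have probability at least $2^{-k-1}$, and their symmetric difference has probability at most $\epsilon_1$. Exchanging one for the other thus changes any conditional probability by $O(2^k\epsilon_1)$.

It follows that $p$ and $q$ satisfy all the links of the second list, with $O(2^k\epsilon_1)$ in place of $\delta$. Since~(\ref{bias}) was derived from the links alone,
\begin{equation}
P(a_2=0\,|\,a_1=s)=\tfrac12+O(\epsilon_2+2^k\epsilon_1\epsilon_2^{-3}).
\end{equation}
The strings $(a_1a_2,b_1b_2)$ therefore have unfairness $O(\epsilon_2+2^k\epsilon_1\epsilon_2^{-3})$. We make this small by choosing first $\epsilon_2$ and then $\epsilon_1$.\hfill$\square$

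\section{What certainties cannot do}
\label{limits}

One observer is not enough for Theorem~1, since all certainties about a single entity are respected by assigning to each observation one of its possible outcomes. The dimension four and the presence of $\epsilon$ are equally unavoidable.\\

\noindent\textbf{Theorem 3}: \emph{Consider a finite list of tests that some quantum system passes with certainty, mixed states and generalized measurements being allowed. Consider any bit computed from the outcomes of one test.}

\emph{(i) If there are two entities, one of which has dimension at most three, then some non-signalling behavior with $\delta=0$ gives the bit a probability differing from $\frac12$ by at least $\frac16$.}

\emph{(ii) For any finite number of entities, of any dimension, some non-signalling behavior with $\delta=0$ gives the bit a probability different from $\frac12$.}\\

For (i), take a pure state $\psi$ in the support of the given state. It also passes all the tests, and has Schmidt rank $d\leq3$. We may restrict both measurements to the $d$-dimensional Schmidt supports.

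If $d=2$, we use the theorem of Brassard, M\'ethot and Tapp~\cite{BMT}: a two-player game that is won with certainty by generalized measurements on two qubits is also won with certainty by a deterministic classical strategy. The bit is then fixed.

If $d=1$ or $d=3$, we use a matching argument, similar to one of Schumacher and Westmoreland~\cite{SW}. The ranges of the effects of an observation span $\mathbb{C}^d$. For each observation, we fix a basis of $\mathbb{C}^d$ in which each vector belongs to the range of some effect, and we label that vector by the corresponding outcome. Let $(\xi_j)$ and $(\chi_l)$ be the two bases involved in a test. The matrix $\langle\xi_j\otimes\chi_l|\psi\rangle$ is invertible, so there is a permutation $\pi$ for which all the entries $(j,\pi(j))$ are nonzero. The corresponding pairs of outcomes have nonzero quantum probability, and hence are successes.

Now draw $j$ uniformly, and output the labels of $\xi_j$ and $\chi_{\pi(j)}$. Each observer receives the label of a uniformly drawn vector of his or her own basis, so this behavior is non-signalling. It never fails, and all its probabilities are multiples of $1/d$, which proves (i).

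For (ii), we may assume that the quantum probability of the bit is $\frac12$. By purification and Naimark dilation, we may also assume that the state $\psi$ is pure and the measurements projective. Let $\Pi$ be the projection on the value $0$ of the bit, and let $\phi=(\Pi-\frac12)\psi$. To a joint outcome with projection $Q$, assign the number
\begin{equation}
\langle\psi|Q|\psi\rangle+t\,\mathrm{Re}\langle\phi|Q|\psi\rangle .
\end{equation}
These numbers sum to one in each test, because $\phi\perp\psi$. Being linear in $Q$, they give to any group of observers marginals independent of the others' observations. They vanish whenever the quantum probability does, for then $Q\psi=0$. As there are finitely many of them, they are all nonnegative for small $t>0$. We have thus a non-signalling behavior with $\delta=0$, in which the bit has probability $\frac12+\frac t4$.\hfill$\square$\\

Part (ii) is closely related to the theorem of Ramanathan \emph{et al.}~\cite{Extremal} that no nonlocal extremal non-signalling behavior is quantum.

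\section{Observing with poor choices}
\label{poor}

No finite series of observations can establish that $\delta=0$. One may worry that observers whose choices are very biased could be misled, and shown only the tests that succeed. The error term in our theorems lets us remove this worry.

Suppose that the observers' only randomness is a Santha-Vazirani source~\cite{SV} of bias $\mu<\frac12$. This means that each of its bits takes either value with probability at least $\frac12-\mu$, given the earlier bits and the prior classical information $h$. From here on everything is conditioned on $h$, on which the apparatuses may depend arbitrarily. As is customary~\cite{Gallego,KA}, we assume that, given $h$, the source is correlated with the apparatuses only through the observations requested of them.

Take the list of Theorem~2 with accuracy $\epsilon/2$, and let $N$ be its length. Map the strings of $\ell=\lceil\log_2N\rceil$ bits onto the list. The procedure is as follows. Use the source to draw $M=2^m$ tests $j_1,\dots,j_M$, and then $m$ more bits to draw an index $R\in\{1,\dots,M\}$. Perform $j_1,\dots,j_{R-1}$ in succession on the same two apparatuses, and abort if any test fails. Otherwise perform the target in round $R$, keep its strings $(a,b)$, and do not use the apparatuses again. The idea of keeping only the last round, at a random stopping time, is due to Barrett, Colbeck and Kent~\cite{BCK}.

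An adversary, Eve, learns $h$, all the source bits, and all the outcomes before round $R$. She then chooses an observation $\zeta$ on an entity of her own, and obtains an outcome $o$. We impose only the time-ordered non-signalling conditions. The distribution of $o$ does not depend on the tests, and that of the observers' outcomes does not depend on $\zeta$. Given $\zeta$, $o$ and the earlier rounds, each round is described by a non-signalling behavior that does not depend on the later tests.

Define the \emph{error} as the probability of not aborting, multiplied by the mean unfairness of $(a,b)$ conditioned on not aborting and on everything Eve knows.\\

\noindent\textbf{Theorem 4}: \emph{For all $\mu<\frac12$, $k\geq1$ and $\epsilon>0$, there is an $M$ for which the error is at most $\epsilon$. With the ideal quantum entities the procedure never aborts. For $k=1$ and fixed $\mu$, $M$ can be taken polynomial in $1/\epsilon$.}\\

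For given $j_1,\dots,j_{r-1}$, consider the probability that the first $r-1$ rounds succeed and that a test $j$, performed in round $r$, fails. Let $F_r$ be the sum of these probabilities over all $N$ tests $j$.

We apply Theorem~2 to round $R$, conditioned on Eve's knowledge, and bound $\delta$ by the sum of the $N$ conditional failure probabilities. For fixed source bits and earlier outcomes, $\zeta$ is fixed, and averaging this sum over $o$ gives a result that does not depend on $\zeta$. Summing then over the successful earlier outcomes, we find that the error is at most $\epsilon/2+C'\,\mathbb{E}F_R$, the expectation being over the source.

Each test is drawn with probability at least $\nu=(\frac12-\mu)^\ell$, whatever was drawn before. Hence $\nu\,\mathbb{E}F_r$ is at most the probability that the first failure would occur in round $r$, if all $M$ tests were performed. These events are disjoint, so $\sum_r\mathbb{E}F_r\leq1/\nu$. Given $j_1,\dots,j_M$, no value of $R$ has probability above $(\frac12+\mu)^m$. The error is therefore at most
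\begin{equation}
\frac\epsilon2+C'\,\frac{(\frac12+\mu)^m}{(\frac12-\mu)^\ell},
\end{equation}
which is below $\epsilon$ for large $m$. For $k=1$ we can use Theorem~1, where $N$ and $C'$ are $O(\epsilon^{-3})$. It then suffices to take $m$ proportional to $\log(2/\epsilon)$, with a factor depending on $\mu$.\hfill$\square$\\

We know of no earlier procedure that combines two apparatuses, a public source of arbitrary bias, and security based on non-signalling alone. Colbeck and Renner~\cite{CR} need $\mu<0.058$. Ramanathan, Banacki and Horodecki~\cite{Public} need $\mu<0.09$, unless the apparatuses behave as quantum theory prescribes. Gallego \emph{et al.}~\cite{Gallego} use a growing number of apparatuses, Refs.~\cite{Two,HardyRA} use a private source, and Kessler and Arnon-Friedman~\cite{KA} assume a quantum adversary. Several of these procedures tolerate a constant level of noise, which ours does not. Ours is guaranteed to complete with high probability only if the failure probability per round is small compared with $1/M$.

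\section{The limits of control}
\label{control}

Let us finally return to the picture of measurement from which we started. In Ref.~\cite{Observer}, following Aerts' hidden measurement approach~\cite{Aerts,Bloch}, a quantum measurement is viewed as a product of deterministic interactions, among which the observer is unable to select. In Aerts' elastic band model this inability is accidental. By changing the elastic one can bias the outcome, or fix it, without spoiling any of the certainties.

Our results show that for suitable pairs of entities it cannot be accidental. We may include in $h$ the hidden interaction that each observation would select, or any partial control over it. By~(\ref{hidden}), if this information shifts the probability of Alice's bit by more than $\epsilon$, then one of three things must happen: some test is excluded altogether, some test can fail, or the statistics on one side, given $h$, depend on the choice made on the other. This does not contradict the hidden measurement approach, whose joint interactions are not required to be local. It does mean that an observer who acquired such control while leaving the certainties intact would be able to signal.

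Some questions remain open. We have not optimized the constants, and we do not know whether the exponent $3$ in Theorem~1 can be lowered. Our state also depends on $\epsilon$, and approaches a maximally entangled one as $\epsilon\to0$. Lastly, Theorem~3 excludes a fair bit for three-level entities, but not a fair choice among three outcomes. It would be interesting to know whether the two spin-$1$ entities of Conway and Kochen, slightly unbalanced, can be forced by finitely many certainties to behave like a fair three-sided die.

\end{document}
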